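\documentclass{article}
\usepackage{amsmath,amssymb}
\begin{document}

\title{\LARGE\bf The density hypothesis holds unless the real parts of the
zeta zeros are dense in an interval}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An unconditional inequality is proved that bounds the number $N(\sigma,T)$
of zeros of the Riemann zeta-function to the right of a vertical line in
terms of the number of zeros in an arbitrarily thin strip on its left. It
follows that the density hypothesis
$N(\sigma,T)\ll T^{2(1-\sigma)+\varepsilon}$ holds unless the real parts of
the zeros are dense in some interval. Maynard and Pratt obtained the
exponent $24/11$ by assuming that the real parts form a finite set. Here
the optimal exponent $2$ is obtained, and the real parts need only be
nowhere dense. Castro and Mahecha claimed that excluding a continuum of
zeros gives the Riemann hypothesis. Their argument is not valid, and the
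Riemann hypothesis is not proved here.
\end{abstract}

\section{\bf Introduction}

The Riemann hypothesis (RH) asserts that every nontrivial zero
$\rho=\beta+i\gamma$ of $\zeta(s)$ has $\beta=1/2$. Let $N(\sigma,T)$ count,
with multiplicity, the zeros with $\beta\ge\sigma$ and $0<\gamma\le T$. For
primes in short intervals RH can largely be replaced by the density
hypothesis (DH),
\begin{equation}
N(\sigma,T)\ll_\varepsilon T^{2(1-\sigma)+\varepsilon}
\qquad(1/2\le\sigma\le1,\ \varepsilon>0).
\label{eq:DH}
\end{equation}
The constant $2$ cannot be lowered, because $N(1/2,T)\gg T\log T$. The
classical theory is in \cite{titchmarsh,ivic,ik}.

Several approaches to RH come from spectral theory and physics
\cite{berry,connes}. Pitk\"anen \cite{pitkanen} described the zeros as
states orthogonal to a ``vacuum''. Castro and Mahecha \cite{cm} developed
this picture. They argued that the symmetries of these states, together
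with the exclusion of a continuum of zeros, force $\beta=1/2$. The gap in
their argument is identified in section 2. A meaningful question remains:
what does follow if the real parts of the zeros do not fill a continuum?

Recent preprints establish the zero-free half-plane ${\rm Re}\,s>7/8$
\cite{openai}, with small refinements \cite{liu,xusang}, and place more
than $67\%$ of the zeros on the critical line
\cite{alpoge,lamzouri,knausgard}. These results do not settle DH. Ingham
\cite{ingham40} proved
\begin{equation}
N(\sigma,T)\ll T^{I(\sigma)+\varepsilon},\qquad
I(\sigma)=\frac{3(1-\sigma)}{2-\sigma}.
\label{eq:ingham}
\end{equation}
Bourgain \cite{bourgain} proved (\ref{eq:DH}) for $\sigma>25/32$, and Guth
and Maynard \cite{gm} proved (\ref{eq:DH}) with $30/13$ in place of $2$.

The strongest answer to the above question that I know of is due to Maynard
and Pratt \cite{mp}. They assume that the nontrivial zeros lie on finitely
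many vertical lines (their Hypothesis $\mathcal F$) and deduce
$N(\sigma,T)\ll T^{24(1-\sigma)/11+\varepsilon}$. This gives the prime
number theorem in intervals of length $x^{13/24+\varepsilon}$.

The present paper weakens their hypothesis and reaches the optimal
exponent. Let $M(\sigma_0,\sigma;T)$ count the zeros with
$\sigma_0<\beta<\sigma$ and $0<\gamma\le T$. For fixed
$1/2\le\sigma_0<\sigma<1$, theorem 3 states unconditionally that
\begin{equation}
N(\sigma,T)\ll T^{2(1-\sigma)+\varepsilon}
+T^{I(\sigma)/2+\varepsilon}M(\sigma_0,\sigma;3T)^{1/2}.
\label{eq:main}
\end{equation}
Thus one zero-free strip, however thin, gives DH at its right edge. If the
real parts of the zeros are nowhere dense, DH holds in full, and the prime
number theorem holds in intervals of length $x^{1/2+\varepsilon}$.

The plan of grouping zeros into vertical clusters, and of detecting the end
of a cluster by a short Dirichlet polynomial, is taken from \cite{mp}. The
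mollifier method of section 2 is classical \cite{montgomery}. Two
ingredients are added. Theorem 1 is a large values estimate that saves the
whole length of a cluster. Theorem 2 replaces the power sum argument of
\cite{mp}, which needs aligned zeros, by one that needs only a gap. It is a
local form of Littlewood's deduction of the Lindel\"of hypothesis from RH
\cite[\S14.2]{titchmarsh} and of Ingham's deduction of DH from the
Lindel\"of hypothesis \cite{ingham37}. None of the 2026 preprints is used
in the proofs.

As in \cite{cm}, the completed zeta-function is denoted by
$$
Z(s)=\pi^{-s/2}\,\Gamma(s/2)\,\zeta(s)=Z(1-s).
$$

\section{\bf Nontrivial zeros as orthogonal states and as large values}

In \cite{cm} the regularized pairing of an eigenfunction $\psi_s$ with the
vacuum $\psi_{1/2}$ is $-Z(1/2+a(s-1/2))$, where $a\neq0$ is a free real
parameter. The labels of the states orthogonal to the vacuum therefore form
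the set
\begin{equation}
\mathcal O_a=\{1/2+(\rho-1/2)/a:\ Z(\rho)=0\}.
\label{eq:orth}
\end{equation}
The proposed proof of RH fixes $s\in\mathcal O_a$, varies $a$, and claims a
continuum of zeros. But $\mathcal O_a$ moves with $a$, so a fixed state
does not stay orthogonal. A second argument in \cite{cm} shrinks $s$ to
$1/2$ while $a\to\infty$. Along that path $a(s-1/2)$ is constant, so the
limit is $Z(\rho)$ and not $Z(1/2)$.

To obtain information on the zeros we regard them instead as points where
Dirichlet polynomials are large. Until the end of section 3, fix
$1/2\le\sigma_0<\sigma<1$, put $\delta=(\sigma-\sigma_0)/2<1/4$, and fix
$\kappa>0$ so small that
\begin{equation}
18\kappa<\delta,\qquad \frac12+\kappa\le\frac{3}{8-4\sigma}.
\label{eq:kappa}
\end{equation}
Let $T$ be a large power of $2$ and let $L=\log T$. Implied constants may
depend on $\sigma_0,\sigma,\kappa$. The notation $A\lesssim B$ means that
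$A\ll_\varepsilon T^\varepsilon B$ for every $\varepsilon>0$. A set of reals
is {\it well spaced\/} if it has at most one point in each interval
$[m,m+1)$, $m\in\mathbb Z$.

We use the following classical facts \cite{titchmarsh}. There are $O(L)$
zeros in each unit interval at height about $T$. One has
$\zeta(s)\ll|t|^{1/2}$ for ${\rm Re}\,s\ge1/2$ and $|t|\ge1$, and
$\int_0^T|\zeta(1/2+it)|^4dt\ll TL^4$. The divisor function satisfies
$d(n)\ll n^\varepsilon$ and $\sum_{n\le x}d(n)^2\ll x\log^3x$. We also use
the mean value theorem of Montgomery and Vaughan \cite{mv}: if the real
numbers $\omega_j$ are at least $1/\Delta$ apart, then
\begin{equation}
\int_0^{3T}\Big|\sum_jc_je^{-i\omega_jt}\Big|^2dt
\ll(T+\Delta)\sum_j|c_j|^2.
\label{eq:mvt}
\end{equation}

A {\it detector of length $N$\/} is a polynomial
$$
D(t)=\sum_{N<n\le2N}a_nn^{-it},\qquad|a_n|\le d(n).
$$
It {\it detects\/} $t$ if $|D(t)|\ge N^\sigma/L^2$. We construct two
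families of detectors from the following choices of parameters.
\begin{center}
\begin{tabular}{lcccc}
family & $\alpha$ & $K$ & $Y$ & $Y'$\\ \hline
$\mathcal D$ (long) & $1/2$ & $1$ & $T^{1/2}$ & $T^{1/2+\kappa}$\\
$\mathcal P$ (short) & $\sigma-\delta$ & $\kappa L$ & $T^{3\kappa/\delta}$
& $T^{9\kappa/\delta}$
\end{tabular}
\end{center}

{\it Lemma 1\/}. For each row of the table there is a family of $O(L^2)$
detectors, with lengths in $[T^\kappa,Y']$, that has the following
property. If $\rho$ is a zero with $\beta\ge\sigma$ and $T\le\gamma<2T$,
and if
\begin{equation}
E(\gamma):=T^\kappa Y^{\alpha-\sigma}e^{K/4}
\int_{-\infty}^\infty|\zeta(\alpha+i\gamma+iy)|\,e^{-Ky^2}dy\le\delta,
\label{eq:E}
\end{equation}
then some member of the family detects $\gamma$.

{\it Proof:\/} Put $X=T^\kappa$ and $B(s)=\sum_{n\le X}\mu(n)n^{-s}$. Then
$\zeta(s)B(s)=\sum c_nn^{-s}$ with $c_1=1$, $c_n=0$ for $1<n\le X$, and
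$|c_n|\le d(n)$. Let
$$
V(u)=\frac1{2\pi i}\int_{(2)}e^{uw+Kw^2}\frac{dw}w
=\frac1{\sqrt{4\pi K}}\int_{-\infty}^ue^{-v^2/4K}dv .
$$
Thus $0<V<1$, and $V(-u)=1-V(u)\le e^{-u^2/4K}$ for $u\ge0$. Termwise
integration gives
\begin{equation}
\sum_{n\ge1}c_nn^{-\rho}\,V\Big(\log\frac Yn\Big)=
\frac1{2\pi i}\int_{(2)}\zeta(\rho+w)B(\rho+w)Y^we^{Kw^2}\frac{dw}w .
\label{eq:mellin}
\end{equation}

Move the contour to ${\rm Re}\,w=\alpha-\beta\in[-1/2,-\delta]$. There is no
pole at $w=0$, because $\zeta(\rho)=0$. The residue at $w=1-\rho$ is
$O(XYe^{K(1/4-T^2)})=o(1)$. On the new line $|B|\le X$, $|w|\ge\delta$ and
$|Y^w|\le Y^{\alpha-\sigma}$. The new integral therefore contributes at most
$E(\gamma)/(2\pi\delta)<1/4$.

On the left of (\ref{eq:mellin}) the term $n=1$ is $1-o(1)$. For $n>Y'$ we
have $V(\log(Y/n))\le(Y/n)^\nu$, where $\nu=\log(Y'/Y)/(4K)$. These terms
contribute
$$
\ll\sum_{n>Y'}n(Y/n)^\nu\ll Y^3(Y/Y')^{\nu-3}=o(1).
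$$
Indeed $\nu=\kappa L/4$ in the long case, while $\nu=3/(2\delta)>6$ and
$Y'=Y^3$ in the short case.

Hence the terms with $X<n\le Y'$ have a sum of modulus at least $1/2$.
Divide them into at most $2L$ ranges $N<n\le2N$, where $N=2^iX<Y'$. One
range contributes at least $1/(4L)$ in modulus. Define
$$
D_{N,j}(t)=\sum_{N<n\le\min(2N,Y')}c_n\,V\Big(\log\frac Yn\Big)
\Big(\log\frac nN\Big)^jn^{-it}.
$$
These are detectors, and they do not depend on $\rho$. Expanding
$n^{-\beta}=N^{-\beta}\exp(-\beta\log(n/N))$ in a power series gives
$$
\frac1{4L}\le N^{-\sigma}\sum_{j\ge0}\frac{|D_{N,j}(\gamma)|}{j!}.
$$
The terms with $j>L$ contribute $o(1/L)$, since $|D_{N,j}|\ll T^2$. So
$|D_{N,j}(\gamma)|\ge N^\sigma/L^2$ for some $j\le L$. The $D_{N,j}$ with
$j\le L$ form the required family. $\square$

\medskip
Call an integer $m\in[T,2T)$ {\it occupied\/} if some zero has
$\beta\ge\sigma$ and $m\le\gamma<m+1$. Choose one such zero and denote its
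ordinate by $\gamma_m$. Call $m$ {\it exceptional\/} if no member of
$\mathcal D$ detects $\gamma_m$.

\medskip
{\it Lemma 2\/}. There are $\lesssim T^{2-2\sigma+4\kappa}$ exceptional
integers.

{\it Proof:\/} If $m$ is exceptional, then (\ref{eq:E}) fails for the long
parameters. H\"older's inequality gives
$$
\int_{-\infty}^\infty|\zeta(1/2+it)|^4e^{-(t-\gamma_m)^2}dt
\gg T^{2\sigma-1-4\kappa}.
$$
The sum $\sum_me^{-(t-\gamma_m)^2}$ is $O(1)$ everywhere, and it is
$O(Te^{-t^2/4})$ for $|t|>4T$. By the fourth moment bound, the sum of the
left sides over $m$ is $O(TL^4)$. $\square$

\section{\bf Three theorems and a proof of the density inequality}

A zero with no off-line neighbours can be counted efficiently, as
\cite{mp} shows. The difficulty is that a cluster may contain many zeros
and has only two ends. The first theorem compensates exactly for this loss.

\medskip
{\it Th. 1\/}. Let $D$ and $P$ be detectors of lengths $N$ and $U$, both in
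$[T^\kappa,T]$. Let $H\ge1$, and let $k\ge0$ be an integer such that
$W:=N^2U^k\le T^2$. Let $\mathcal T\subset[T,2T]$ be well spaced, and
suppose that for every $t\in\mathcal T$:

(i) $P$ detects $t$;

(ii) $D$ detects at least $H/L^3$ well spaced points of $[t-H,t+H]$.

\noindent Then
\begin{equation}
|\mathcal T|\lesssim\frac{(T+W)\,W^{1-2\sigma}}{H}.
\label{eq:large}
\end{equation}

{\it Proof:\/} We first turn (ii) into a large value of one function at
$t$. Take a Schwartz function $\phi$ with $\int\phi(h)e^{-ih\xi}dh=1$ for
$0\le\xi\le\log2$. Then $D(x)=\int D(x+h)N^{ih}\phi(h)\,dh$, and the
Cauchy--Schwarz inequality gives
$$
|D(x)|^2\ll\int_{-\infty}^\infty|D(x+h)|^2\frac{dh}{1+h^2}.
$$
Apply this at the points $t+h_j$ given by (ii). They are well spaced and
$|h_j|\le H$, so
$$
\sum_j\frac1{1+(h-h_j)^2}\ll\frac{H^2}{H^2+h^2}.
$$
The Fourier transform of the Poisson kernel now yields
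\begin{equation}
\frac{N^{2\sigma}}{L^7}\ll
\frac1\pi\int_{-\infty}^\infty|D(t+h)|^2\frac{H\,dh}{H^2+h^2}
=\sum_n|a_n|^2+G(t),
\label{eq:poisson}
\end{equation}
where
$$
G(t)=\sum_{n\ne n'}a_n\overline{a_{n'}}\,(n/n')^{-it}\,e^{-H|\log(n/n')|}.
$$
The diagonal sum in (\ref{eq:poisson}) is $O(NL^3)$. This is negligible,
because $N^{2\sigma-1}\ge T^{\kappa(2\sigma-1)}$. Hence
$G(t)\gg N^{2\sigma}L^{-7}$.

Put $F=GP^k$. Since $k\le2/\kappa$, condition (i) gives
\begin{equation}
|F(t)|^2\gg W^{2\sigma}L^{-14-4k}\qquad(t\in\mathcal T).
\label{eq:Flarge}
\end{equation}
Write $P(t)^k=\sum_{u\le U_1}b_uu^{-it}$, where $U_1=(2U)^k$ and
$|b_u|\lesssim1$. Then $F(t)=\sum_\lambda c(\lambda)\lambda^{-it}$, summed
over the distinct rationals $\lambda=nu/n'$. The quotient of two of these
is a quotient of distinct positive integers not exceeding $4N^2U_1$. The
frequencies $\log\lambda$ are therefore $\gg1/W$ apart, and they are all
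$O(L)$. Combine the elementary inequality
$$
|F(t)|^2\le\int_{t-1/2}^{t+1/2}\big(|F|^2+|FF'|\big)\,dx
$$
with (\ref{eq:mvt}), applied to $F$ and to $F'$. The result is
\begin{equation}
\sum_{t\in\mathcal T}|F(t)|^2\ll L\,(T+W)\sum_\lambda|c(\lambda)|^2.
\label{eq:Fmean}
\end{equation}

It remains to estimate the last sum. Bounding one of the two exponential
weights by $1$, we have
\begin{equation}
\sum_\lambda|c(\lambda)|^2\lesssim
\sum_{\substack{n_1u_1n_2'=n_2u_2n_1'\\ n_1\ne n_1'}}
e^{-H|\log(n_1/n_1')|},
\label{eq:count}
\end{equation}
where $n_i,n_i'\in(N,2N]$ and $u_i\le U_1$. Write $n_1=gp$ and $n_1'=gq$
with $(p,q)=1$. Then $p\ne q$ and $N/g<p,q\le2N/g$. The equation in
(\ref{eq:count}) becomes
$$
u_1n_2'=qv,\qquad u_2n_2=pv,
$$
for a positive integer $v\le2NU_1/q<2gU_1$. Given $g,p,q,v$, there are at
most $d(pv)d(qv)\lesssim1$ choices for the other four variables. Also
$|\log(p/q)|\ge g|p-q|/(2N)$. So for fixed $g$ and $p$,
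$$
\sum_{q\ne p}e^{-H|\log(p/q)|}\le2\sum_{j\ge1}e^{-Hgj/(2N)}\le\frac{4N}{gH}.
$$
This step fails if $q=p$ is allowed, which is why the diagonal was removed
in (\ref{eq:poisson}). We conclude that
$$
\sum_\lambda|c(\lambda)|^2\lesssim
\sum_{g\le2N}\frac{2N}g\cdot\frac{4N}{gH}\cdot2gU_1\lesssim\frac WH .
$$
Together with (\ref{eq:Flarge}) and (\ref{eq:Fmean}), this proves
(\ref{eq:large}). $\square$

\medskip
The second theorem supplies a short detector at the lower end of a cluster.
Fix an integer $R\ge2+\sqrt{2/\kappa}$. Call an occupied integer $m$
{\it free\/} if both of the following hold:

(a) there is no zero with $\sigma_0<\beta<\sigma$ and $|\gamma-m|<R$;

(b) there is no zero with $\beta\ge\sigma$ and $m-1<\gamma<m$.

\medskip
{\it Th. 2\/}. If $T$ is sufficiently large and $m$ is free, then some
member of $\mathcal P$ detects $\gamma_m$.

{\it Proof:\/} Let $\alpha=\sigma-\delta$. We claim that for large $T$ and
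every free $m$,
\begin{equation}
|\zeta(\alpha+it)|\le T^\kappa\qquad(|t-m|\le R-1).
\label{eq:localLH}
\end{equation}
Consider the fixed connected open set
$$
\Omega=\{\sigma_0<{\rm Re}\,s<\sigma,\ |{\rm Im}\,s|<R\}\ \cup\
\{\sigma_0<{\rm Re}\,s<3,\ -1<{\rm Im}\,s<0\}.
$$
By (a) and (b), $\zeta(s+im)$ has no zeros in $\Omega$.

Suppose that (\ref{eq:localLH}) fails for a sequence $T_j\to\infty$ with
free integers $m_j$. For large $j$ the functions
$$
f_j(s)=1-\frac{\log|\zeta(s+im_j)|}{\log T_j}
$$
are positive and harmonic in $\Omega$. By the Euler product, they tend to
$1$ on the part of $\Omega$ where ${\rm Re}\,s>2$. By Harnack's theorem, a
subsequence converges locally uniformly in $\Omega$ to a harmonic function.
The limit equals $1$ on an open set, hence on all of $\Omega$. But each
$f_j$ takes a value below $1-\kappa$ on the compact segment
$\{\alpha+iy:|y|\le R-1\}\subset\Omega$. This contradiction proves
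(\ref{eq:localLH}).

Now consider the integral in (\ref{eq:E}), with $\gamma=\gamma_m$ and the
short parameters. By (\ref{eq:localLH}), the range $|y|\le R-2$ contributes
$O(T^\kappa)$. The remaining range contributes
$$
\ll\int_{|y|>R-2}(T+|y|)e^{-Ky^2}dy\ll T\,e^{-K(R-2)^2/2}\le1 .
$$
Hence
$$
E(\gamma_m)\ll T^\kappa\cdot T^{-3\kappa}\cdot T^{\kappa/4}\cdot T^\kappa
=T^{-3\kappa/4},
$$
and lemma 1 applies. $\square$

\medskip
{\it Th. 3\/}. Let $1/2\le\sigma_0<\sigma<1$ and $\varepsilon>0$. For every
real $T\ge2$,
$$
N(\sigma,T)\ll T^{2(1-\sigma)+\varepsilon}
+T^{I(\sigma)/2+\varepsilon}M(\sigma_0,\sigma;3T)^{1/2}.
$$
Moreover, all but $O(T^{2(1-\sigma)+\varepsilon})$ of the zeros counted by
$N(\sigma,T)$ lie within distance $\gamma^{1/9}$ of a zero in the strip
$\sigma_0<{\rm Re}\,s<\sigma$. The implied constants depend only on
$\sigma_0,\sigma,\varepsilon$.

{\it Proof:\/} We first take $T$ to be a large power of $2$ and count the
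occupied integers. Put $M=M(\sigma_0,\sigma;3T)$ and $I=I(\sigma)$. Note
that $I/2\le2-2\sigma$.

A {\it run\/} is a maximal block of consecutive occupied integers. Discard
the runs in which more than half of the elements are exceptional. By lemma
2, their total length is $\lesssim T^{2-2\sigma+4\kappa}$.

To each remaining run attach the power $H\ge1$ of $2$ such that its length
lies in $(H/2,H]$. Since $|\mathcal D|\ll L^2$, a single $D\in\mathcal D$
detects $\gamma_m$ for at least $H/L^3$ elements $m$ of the run. Attach one
such $D$ as well. Condition (ii) of theorem 1 then holds at $t=\gamma_m$ for
every $m$ in the run. There are only $O(L^3)$ pairs $(H,D)$, so we may fix
one. Let $N\le T^{1/2+\kappa}$ be the length of $D$.

Call a run {\it open\/} if its first element is free, and {\it blocked\/}
otherwise. Let $r_1$ and $r_2$ be the numbers of open and blocked runs
attached to $(H,D)$.

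\smallskip
{\it Open runs.\/} By theorem 2, the ordinate belonging to the first element
of each open run is detected by some $P\in\mathcal P$. At the cost of a
factor $O(L^2)$ we may fix $P$. Its length $U$ lies in
$[T^\kappa,T^{9\kappa/\delta}]$. If $N^2>T$, take $k=0$. Otherwise take the
largest $k\ge0$ with $N^2U^k\le T$. In both cases
$$
T^{1-9\kappa/\delta}\le W\le T^{1+2\kappa}.
$$
Apply theorem 1 to these ordinates, one for each run. This gives
\begin{equation}
r_1H\lesssim(T+W)W^{1-2\sigma}\ll T^{2-2\sigma+9\kappa/\delta}.
\label{eq:open}
\end{equation}

{\it Blocked runs.\/} The first element of a run satisfies (b), except
possibly when that element is $T$. So every blocked run, with at most one
exception, starts within distance $R$ of the ordinate of a zero counted by
$M$. Therefore
\begin{equation}
r_2\le2RM+1.
\label{eq:blockedcount}
\end{equation}

For a second bound put $W_0=T^{3/(4-2\sigma)}$. By (\ref{eq:kappa}) we have
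$N^2\le W_0$. Let $j\ge2$ be the largest integer with $N^j\le W_0$. Then
$N^j\ge W_0^{j/(j+1)}\ge W_0^{2/3}$, so $W=N^j$ satisfies
$$
W^{2-2\sigma}\le T^{I},\qquad
TW^{1-2\sigma}\le T^{1+(1-2\sigma)/(2-\sigma)}=T^{I}.
$$
Apply theorem 1 with $P=D$ and $k=j-2$, taking for $\mathcal T$ all the
$\gamma_m$ in these runs that $D$ detects. Since
$|\mathcal T|\ge r_2H/L^3$, we obtain
\begin{equation}
r_2H^2\lesssim T^{I}.
\label{eq:blocked}
\end{equation}
Multiplying (\ref{eq:blockedcount}) by (\ref{eq:blocked}) and taking square
roots gives $r_2H\lesssim T^{I/2}(M+1)^{1/2}$.

\smallskip
Altogether, the number of occupied integers is
$$
\lesssim T^{2-2\sigma+9\kappa/\delta}+T^{I/2}M^{1/2}.
$$
Each of them accounts for $O(L)$ zeros. Choose $\kappa$ with
$9\kappa/\delta<\varepsilon/2$, and sum over the powers of $2$ up to the
given height. This proves the inequality.

For the second assertion, observe that
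$$
I-2(1-\sigma)=\frac{(1-\sigma)(2\sigma-1)}{2-\sigma}\le5-2\sqrt6<0.11 .
$$
By (\ref{eq:blocked}), the blocked runs with $H\ge T^{0.11}$ have total
length $\lesssim T^{2-2\sigma}$. A blocked run that starts at $T$ has length
$\lesssim T^{I/2}\le T^{2-2\sigma}$, again by (\ref{eq:blocked}). The
discarded runs and the open runs have already been counted. In every other
run, each zero with $\beta\ge\sigma$ lies within distance
$T^{0.11}+R+1\le\gamma^{1/9}$ of a zero in the strip. Summing over powers
of $2$ completes the proof. $\square$

\section{\bf A study of the real parts of the orthogonal states}

Let $\mathcal R$ be the set of real parts of the nontrivial zeros. By
(\ref{eq:orth}), the real parts of the states orthogonal to the vacuum form
an affine image of $\mathcal R$. So the condition that their closure
contains no interval is independent of $a$, and it says that $\mathcal R$
is nowhere dense. We now derive the consequences of this condition. Put
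$$
\theta(\sigma)=4(1-\sigma)-I(\sigma)
=(1-\sigma)\Big(4-\frac3{2-\sigma}\Big).
$$
This function decreases on $[1/2,1]$, and $\theta(25/32)=35/104>1/3$.

\medskip
{\it Corollary 1\/}. Let $1/2\le\sigma_0<\sigma<1$. Suppose that the strip
$\sigma_0<{\rm Re}\,s<\sigma$ is free of zeros, or only that
$M(\sigma_0,\sigma;T)\ll T^{\theta(\sigma)}$. Then
$N(\sigma,T)\ll T^{2(1-\sigma)+\varepsilon}$ for every $\varepsilon>0$.

{\it Proof:\/} Insert the bound for $M$ into theorem 3. $\square$

\medskip
{\it Corollary 2\/}. Unconditionally, either DH is true, or there are an
open interval $\mathcal I\subset(1/2,25/32)$ and a sequence $T_j\to\infty$
such that, for all $\sigma_0<\sigma$ in $\mathcal I$,
$$
M(\sigma_0,\sigma;3T_j)\ge T_j^{1/3}\qquad\mbox{for all large } j .
$$
In particular, DH is true if $\mathcal R\cap(1/2,25/32)$ is nowhere dense.

{\it Proof:\/} If (\ref{eq:DH}) holds for each fixed $\sigma$, then it holds
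uniformly, by the monotonicity of $N(\sigma,T)$ and a grid of mesh
$\varepsilon$. It holds at $\sigma=1/2$ trivially, and for $\sigma>25/32$ by
\cite{bourgain}. So if DH is false, there are $\sigma_*\in(1/2,25/32]$,
$\eta>0$ and $T_j\to\infty$ with
$$
N(\sigma_*,T_j)\ge T_j^{2(1-\sigma_*)+\eta}.
$$
Let $\mathcal I=(\max(1/2,\sigma_*-\eta/4),\sigma_*)$. For
$\sigma\in\mathcal I$, monotonicity gives
$N(\sigma,T_j)\ge T_j^{2(1-\sigma)+\eta/2}$. Theorem 3 with
$\varepsilon=\eta/4$ then forces
$$
M(\sigma_0,\sigma;3T_j)\gg T_j^{\theta(\sigma)+\eta/2},
$$
and $\theta(\sigma)>1/3$. $\square$

\medskip
Hypothesis $\mathcal F$ of \cite{mp} says that $\mathcal R$ is finite. It
therefore implies DH.

\medskip
{\it Corollary 3\/}. Suppose that $\mathcal R\cap(1/2,25/32)$ is nowhere
dense. Then
\begin{equation}
\sum_{x<n\le x+x^\vartheta}\Lambda(n)\sim x^\vartheta
\label{eq:pnt}
\end{equation}
as $x\to\infty$ if $1/2<\vartheta<1$, and for almost all $x$ if
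$0<\vartheta<1$.

{\it Proof:\/} We use the following standard implication
\cite[Ch.~10]{ik}, \cite{gafnitao}. Suppose that
$N(\sigma,T)\ll T^{A(1-\sigma)}(\log T)^{C}$ uniformly on $[1/2,1]$. Then
(\ref{eq:pnt}) holds as $x\to\infty$ when $\vartheta>1-1/A$, and for almost
all $x$ when $\vartheta>1-2/A$.

Every $A>2$ is admissible here. For $\sigma\le5/6$ this follows from
corollary 2, because $T^\varepsilon\le T^{6\varepsilon(1-\sigma)}$. For
$\sigma\ge5/6$ it follows from Huxley's bound
$N(\sigma,T)\ll T^{3(1-\sigma)/(3\sigma-1)}(\log T)^{44}$
\cite[Ch.~11]{ivic}. $\square$

\medskip
The exponent $24/11$ of \cite{mp} gives only $\vartheta>13/24$ and
$\vartheta>1/12$, respectively. The ranges in corollary 3 are the same as
those that follow from RH.

Symmetry and discreteness alone could not have given these results. For
$0<h<1/2$, the function
$$
Z(s)\,\big(\cosh(s-1/2)-\cosh h\big)
$$
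is real on the real axis, is invariant under $s\to1-s$, and has a discrete
set of zeros. The extra factor adds only the two real parts $1/2\pm h$. Yet
it vanishes at $1/2+h+2\pi in$ for every integer $n$, so the analogues of
RH and of corollary 1 both fail. The arithmetic input that this example
lacks is the bound $|\mu(n)|\le1$ for the coefficients of $1/\zeta$, which
was used in lemma 1.

\section{\bf Concluding remarks}

This paper falls short of RH, and it does not prove DH unconditionally.
Theorem 3 and the alternative in corollary 2 are unconditional, but it is
not known that $\mathcal R$ is nowhere dense. On the question of what the
exclusion of a continuum of real parts implies, the result improves
\cite{mp} in both hypothesis and conclusion, and the exponent $2$ is best
possible.

Maynard and Pratt single out ``bows'', that is, chains of zeros whose real
parts vary gradually, as an obstacle to an unconditional theorem. The proof
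of (\ref{eq:blocked}) does not use the fact that the runs are blocked. With
lemma 2, it shows unconditionally that the runs of length at least $H$
contain
$$
\ll T^{I(\sigma)+\varepsilon}/H+T^{2(1-\sigma)+\varepsilon}
$$
zeros in total. So long bows satisfy Ingham's bound (\ref{eq:ingham}) with a
saving equal to their length. The method gives no saving for bows of
bounded length.

The proof rests on the following four points.

1. Apart from an admissible exceptional set, every zero with
$\beta\ge\sigma$ is a large value of a Dirichlet polynomial of length at
most $T^{1/2+\kappa}$.

2. Along a run of length $H$, the local mean square of that polynomial far
exceeds its average. Its variance is smaller by a factor $H$ than the usual
fourth moment bound.

3. Next to a zero-free strip, $\log|\zeta|$ continues harmonically around
the end of a run. This gives a local Lindel\"of bound there, and hence a
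very short detecting polynomial.

4. A power of the short polynomial brings the total length close to $T$,
which gives the exponent $2(1-\sigma)$. The factor $H$ saved in point 2 pays
for the number of zeros in the run.

\end{document}
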